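# Coulomb's law for monomers in the dimer model on $\mathbb Z^d$, $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ciucu asked whether holes in a random dimer covering of $\mathbb Z^3$ interact like electric charges. We prove, for every $d\ge3$, that the joint correlation of any number of monomers in general position obeys the superposition principle with the Euclidean Coulomb potential $|x|^{2-d}$. This holds along a set of scales of logarithmic density one, with a slowly varying coupling constant. At all scales we determine the order of the averaged interaction, up to constants for $d\ge4$ and up to one logarithm for $d=3$.

## 1. Introduction

### 1.1 Previous results

Ciucu [Ci1] proved that certain symmetric systems of holes in a planar dimer model obey two-dimensional electrostatics. Further planar cases were proved by Ciucu [Ci2] and by Dubédat [Du], who settled the Fisher–Stephenson conjecture. These proofs use determinantal formulas that are unavailable on $\mathbb Z^3$.

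Ciucu called dimension three "the really compelling case". His Question 15.1 asks whether the normalized correlation of distant holes of charges $q_a$ in $\mathbb Z^3$ is $1-k\sum_{a<b}q_aq_b/|x_a-x_b|$ to first order. Huse, Krauth, Moessner and Sondhi [HKMS] gave heuristic and numerical support for two monomers.

The strongest rigorous results on monomers for $d\ge3$ concern the constant term. Salmhofer and Seiler [SS] proved an infrared bound and long-range order for $d\ge4$. Taggi [Ta] proved long-range order for $d\ge3$; the case $d=3$ was completed in his 2026 correction. Macroscopic loops and general weights are treated in [QT, KTW], and large deviations in [CSW].

The infrared bound limits the averaged interaction from above. To my knowledge, no lower bound with the Coulomb exponent, no rotational invariance and no superposition asymptotics were known in any dimension $d\ge3$.

### 1.2 The theorem

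Fix $d\ge3$. The charge of a site is $q_x=(-1)^{x_1+\dots+x_d}$. Sites of charge $1$ are black and the others are white. Let $\mathbb T$ be the torus of side $L$, a power of $2$, with $N=L^d$ sites. Given monomer activities $\mathbf h=(h_x)$ and $S\subset\mathbb T$, set
$$Z_{\mathbf h}(S)=\sum_{M\text{ matching of }\mathbb T-S}\ \prod_{x\notin S\text{ unmatched}}h_x,\qquad Z_{\mathbf h}=Z_{\mathbf h}(\emptyset),\qquad \langle S\rangle=\frac{Z_{\mathbf h}(S)}{Z_{\mathbf h}} .$$
At $\mathbf h=0$ this is the ratio of the numbers of dimer coverings with and without the holes $S$. For constant $h>0$ it has a limit $\langle S\rangle_h$ as $L\to\infty$.

A *close-packed state* $\langle\cdot\rangle_0$ is a pointwise limit of $\langle\cdot\rangle_h$ along a sequence $h\downarrow0$. By Lemma 3, such limits exist and $m=\langle x\rangle_0$ is a positive constant independent of the sequence. Each defines a Gibbs measure on perfect matchings of $\mathbb Z^d$ through $P(D\subset M)=\langle V(D)\rangle_0$. For distinct sites put
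$$\omega(x_1,\dots,x_n)=m^{-n}\langle x_1,\dots,x_n\rangle_0 .$$
This tends to $1$ as the sites separate (§7.3), which is Ciucu's normalization.

**Theorem.** There are numbers $k_j$ and a set $J\subset\mathbb N$ of density one, depending only on $d$, such that
$$c\le k_j\le C\ \ (d\ge4),\qquad c/j\le k_j\le C\ \ (d=3),\qquad k_{j+1}/k_j\to1\text{ along }J,$$
and every close-packed state has the following properties.

**(a) Order of the interaction.** The function $U(x)=-q_x(\omega(0,x)-1)$ is nonnegative, and for all large $j$,
$$c\,k_j4^j\le\sum_{0<|x|_\infty\le2^j}U(x)\le C\,k_j4^j .$$

**(b) Coulomb's law and superposition.** Let $p_1,\dots,p_n\in\mathbb R^d$ differ pairwise in every coordinate. Let $x_a=x_a(j)$ be sites with $2^{-j}x_a\to p_a$. Then, as $j\to\infty$ in $J$,
$$\omega(x_1,\dots,x_n)=1-k_j\sum_{a<b}\frac{q_{x_a}q_{x_b}}{|x_a-x_b|^{d-2}}+o\big(k_j2^{-(d-2)j}\big).$$

Here $|\cdot|$ is the Euclidean norm, and the total charge is arbitrary.

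**What is not proved.** The theorem falls short of the literal Question 15.1 in four ways.

- The holes are single sites.
- The state is the limit $h\downarrow0$, rather than a limit of cubes.
- Part (b) excludes a density-zero set of scales and the coordinate hyperplanes, and it gives no rate.
- I do not show that $k_j$ converges to a positive limit.

**Method.** At small $h>0$, a fourth-moment identity for two independent matchings shows that local statistics are insensitive to bounded tilts of the activities. This gives a closed flow equation in $h$ for the two-point function (§4). The flow equation forces Debye–Hückel screening at most scales (§5). Chessboard estimates with real and imaginary fields then transfer the result to $h=0$ (§6). The transfer relies on a new bound for third cumulants (Lemma 2).

## 2. Path identities

In this section the graph $G$ is finite and bipartite with degrees at most $2d$, and the activities are positive. Write $\partial_x=\partial/\partial h_x$ and $\partial_f=\sum_x f_x\partial_x$. Define
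$$m_x=\partial_x\log Z=\langle x\rangle,\qquad g(x,y)=-q_xq_y\,\partial_x\partial_y\log Z .$$
Thus $g(x,x)=m_x^2$, and $\langle x,y\rangle=m_xm_y-q_xq_yg(x,y)$ for $x\ne y$. A superscript lists deleted vertices.

Paths are self-avoiding and may consist of one vertex. For a path $\gamma$ put $v_\gamma=\langle V(\gamma)\rangle$ and $a_y(\gamma)=\partial_y\log v_\gamma$. Then $a_y=m_y^{\gamma}-m_y$ if $y\notin\gamma$, and $a_y=-m_y$ if $y\in\gamma$.

**Lemma 1.** We have
$$g(x,y)=\sum_{\gamma:x\to y}v_\gamma^2, \tag{1}$$
$$m_z(\mathbf h)=\sum_y c_y\sum_{\gamma:z\to y}v_\gamma(\mathbf h)v_\gamma(\mathbf h'),\qquad c_y=\begin{cases}h'_y,&q_y=q_z,\\ h_y,&q_y\ne q_z,\end{cases}\tag{2}$$
$$\sum_yh_y\,g(z,y)=m_z, \tag{3}$$
$$m_z^2\sum_{\gamma:x\to y,\ z\in\gamma}v_\gamma^2\ \le\ \sum_{\gamma:x\to y}v_\gamma^2a_z^2=g(x,z)g(z,y). \tag{4}$$
For $z\ne x,y$,
$$m_x^z=m_x-\frac{q_xq_zg(x,z)}{m_z},\qquad \Big|\sqrt{g^z(x,y)}-\sqrt{g(x,y)}\Big|\le\frac{\sqrt{g(x,z)g(z,y)}}{m_z}. \tag{5}$$
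If $|F|,|F'|\le1$ depend on edge sets $E,E'$ with no common endpoint, then
$$|\operatorname{Cov}(F,F')|\le C\sum_{x\in V(E),\,y\in V(E')}g(x,y). \tag{6}$$

*Proof.* Identity (1) is the Heilmann–Lieb path identity [HL, Theorem 6.3].

For (2), superimpose a matching $M_1$ of $G-z$ with activities $\mathbf h$ and a matching $M_2$ of $G$ with activities $\mathbf h'$. The alternating path from $z$ ends at some vertex $y$. This vertex is unmatched in $M_2$ if $q_y=q_z$, and in $M_1$ otherwise. Off the path both matchings are arbitrary. This proves (2), and $\mathbf h'=\mathbf h$ gives (3).

Multiplied by $Z^2$, (1) is a polynomial identity. In it, replace $h_z$ by $h_z-1/m_z$. Then $Z$ becomes $0$ and $Z(\gamma)$ becomes $-Z(\gamma)a_z/m_z$. In particular $Z(x)$ becomes $q_xq_zZg(x,z)/m_z$. This gives the equality in (4). The inequality holds because $a_z=-m_z$ when $z\in\gamma$.

The first part of (5) restates the definition of $g$. The second follows from $v^z_\gamma=v_\gamma(1+a_z/m_z)$, together with (1), (4) and the triangle inequality in $\ell^2$.

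For (6), take independent matchings $M_1,M_2$ and exchange them on every component of $M_1\triangle M_2$ that contains an edge of $E'$. This preserves the law and turns $F'(M_1)$ into $F'(M_2)$. It leaves $F(M_1)$ unchanged unless an alternating path has first edge $e\in E$ and last edge $e'\in E'$.

A given such path alternates with probability $2v_{\gamma'}v_{\gamma''}\le v_{\gamma'}^2+v_{\gamma''}^2$, where $\gamma',\gamma''$ are the subpaths covered by its odd and even edges. Each subpath joins an endpoint of $e$ to an endpoint of $e'$ and determines the whole path. Now sum using (1). ∎

The recursion $1/m_x=h_x+\sum_{y\sim x}m_y^x$ shows that $Z\ne0$ and $\operatorname{Re}m_x>0$ whenever all $\operatorname{Re}h_y>0$ [HL]. Suppose $\mathbf h(s)$ is analytic for $|s|<1$, has positive real parts, and is real at $s=0$. The Schwarz lemma then gives
$$|m_x(s)|\le3m_x(0)\qquad(|s|\le\tfrac12). \tag{7}$$

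**Lemma 2 (third cumulants).** Let $B$ be a vertex set with a perfect matching $\mathcal M$, and suppose $c_0\le m_x\le1/c_0$ on $B$. Put $\Lambda=\max_{z\in B}\sum_{y\in B}g(z,y)$. If $z\in B$ and $f,f':B\to[-1,1]$, then
$$|\partial_z\partial_f\partial_{f'}\log Z|\le C(c_0)\,\Lambda^2 .$$

*Proof.* Let $\mu$ be the measure on paths from $z$ that gives $\gamma:z\to y$ the mass $h_yv_\gamma^2$. Put
$$T(y,y')=\sum_{\gamma:z\to y}v_\gamma^2a_{y'}=\tfrac12\partial_{y'}g(z,y)=-\tfrac12q_zq_y\,\partial_z\partial_y\partial_{y'}\log Z .$$
Then $T(y',y)=q_yq_{y'}T(y,y')$. Extend $T$ bilinearly and $a$ linearly to functions on $B$. It suffices to bound $T$.

Apply $\partial_{h_y}\partial_{h'_{y'}}$ to (2) at $\mathbf h'=\mathbf h$. This gives
$$\mu(a_ya_{y'})=-T(y,y')\qquad\text{if }q_y=q_{y'}. \tag{8}$$

Let $e=bw$ be an edge, with $b$ black. Apply (1) and (3) in $G-\gamma$. They show that the paths that begin with a given $\gamma:z\to b$ and then step to $w$ have total mass $v_\gamma^2(m_w+a_w)$. Add the two directions of traversal and use $T(b,w)+T(w,b)=0$:
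$$\mu(e\in\gamma)=g(z,b)m_w+g(z,w)m_b. \tag{9}$$

Take bounded coefficients $\alpha_e$ and let $X(\gamma)=\sum_{e\in\mathcal M}\alpha_e1_{e\in\gamma}$. Consider the paths that use $e=bw$ and later step from $y$ to $y'$. By (4), their mass is at most
$$\sum_{\gamma:z\to y,\ b\in\gamma,\ y'\notin\gamma}v_\gamma v_{\gamma y'}\le\tfrac12\sum\big(v_\gamma^2+v_{\gamma y'}^2\big)\le Cg(z,b)\big(g(b,y)+g(b,y')\big).$$
Together with (9) and $\Lambda\ge c_0^2$, this gives $\mu(X^2)\le C\Lambda^2$.

Set $f_b=\alpha_em_w$ and $f_w=\alpha_em_b$ for $e=bw\in\mathcal M$. Apply $\partial_{f'}$ to (9), multiply by $\alpha_e$ and sum over $e$. The terms in which the derivative falls on the factor $h_y$ in $\mu$ total $O(\Lambda^2)$, by (4). So do those in which it falls on $m_b$ or $m_w$, since $|\partial_{f'}m_x|\le\Lambda$. Hence
$$T(f,f')=\mu\big(X\,a(f')\big)+O(\Lambda^2). \tag{10}$$

Split $f=f_\bullet+f_\circ$ by colour, and let $Y^2=\mu(a(f_\bullet)^2)+\mu(a(f_\circ)^2)$. The mixed terms in $T(f,f)$ cancel, so (8) gives $T(f,f)=-Y^2$. Taking $f'=f$ in (10) yields $Y^2\le C\Lambda Y+C\Lambda^2$. Therefore $Y\le C\Lambda$.

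Either $f_\bullet$ or $f_\circ$ can be prescribed freely through $\alpha$. So $\mu(a(f')^2)\le C\Lambda^2$ for every bounded $f'$. Now (8) and Cauchy–Schwarz bound $T$ on two functions of the same colour. For $f'$ supported on white sites, (10) bounds $T(f_\bullet,f')=T(f,f')-T(f_\circ,f')$. ∎

## 3. Reflection positivity

For constant $h>0$ the infinite-volume limit exists. Moreover $g$ decays exponentially, uniformly in $L$ and locally uniformly in $h$ [HL, vdB]. By (1) and (4),
$$|\partial_zg(x,y)|^2\le4g(x,y)g(x,z)g(z,y).$$
So Fourier transforms and their $h$-derivatives also converge as $L\to\infty$. Write $m(h)$ and $g_h(x)=g_h(0,x)$ for the limits, and $g_0$ for the two-point function of a close-packed state. By (1) and (3),
$$u_h(k)=h\,\hat g_h(k)/m(h)$$
is the characteristic function of a probability measure on $\mathbb Z^d$ with cubic symmetry.

Let $\xi_e$ be independent standard Gaussians on the edges of $\mathbb T$. Wick's formula gives
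$$Z_{\mathbf h}=E\prod_x\Big(h_x+\sum_{e\ni x}\xi_e\Big).$$
Cut the torus into mirror halves by planes through edge midpoints. Given the $\xi_e$ on the cut, the halves are independent and identically distributed. So the model is reflection positive, with complex conjugation of the activities. Observables are polynomials in the $\partial_x$.

Tile $\mathbb T$ by cubes of dyadic side. Let $\mathbf h^B$ be obtained from $\mathbf h|_B$ by repeated reflection, conjugating at each reflection. The chessboard estimate [FILS] is
$$|Z_{\mathbf h}|\le\prod_B(Z_{\mathbf h^B})^{|B|/N}. \tag{11}$$
Applying Cauchy–Schwarz while repeatedly doubling a single site gives, for any dyadic cube $B$,
$$Z_{h+t1_B}/Z_h\ge(1+tm_x)^{|B|}\qquad\text{when }1+tm_x>0. \tag{12}$$

We use one more external result.

**Taggi's theorem** [Ta, Theorem 2.1, corrected version]. For $d\ge3$ and $\mathbf h=0$, the average of $\langle0,x\rangle$ over white $x\in\mathbb T$ has positive lower limit as $L\to\infty$.

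**Lemma 3.** We have $m(h)\le1$ and $\langle S\rangle_h\le e^{|S|}$. As $h\downarrow0$, $m(h)\to m>0$ and $hm'(h)\to0$.

*Proof.* On the torus, $1=hm_x+\sum_{y\sim x}\langle x,y\rangle\ge2d\,m_x^2$. Then (11) for single sites gives $\langle S\rangle\le Z_{h+1_S}/Z_h\le e^{|S|}$.

Expand (12) with $B=\mathbb T$ to second order in $t$. This gives $dm_x/dh\ge-1$. So $m(h)+h$ is nondecreasing, and the limit $m$ exists.

Fix $n$. By Taggi's theorem and averaging, for large $L$ there is a set $S$ of $n$ black and $n$ white sites with $\sum_{b,w\in S}\langle b,w\rangle\ge cn^2$ at $\mathbf h=0$. Apply (11) to the activities $n^{-1}1_S$ and let $L\to\infty$:
$$1+c\le\exp\Big(2n\int_0^{1/n}m(h)\,dh\Big).$$
Hence $m>0$.

Finally, the functions $\zeta\mapsto m(h\zeta)$ map the right half-plane into itself and converge to $m$ on the positive axis. By Montel's theorem, their derivatives at $1$ tend to $0$. ∎

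Put $\varepsilon(k)=2\sum_i(1-\cos k_i)$. Let $\ell(h)=\log(1/h)$ if $d=3$, and $\ell(h)=1$ if $d\ge4$.

**Lemma 4.**

(i) $\hat g_h(k)\le1/\varepsilon(k)$.

(ii) For $h>0$, and also in any close-packed state, there is a finite positive measure $\nu$ on $[-1,1]\times[-\pi,\pi]^{d-1}$ such that
$$-q_xg(x)=\int\lambda^{n-1}e^{ik\cdot x'}\,d\nu(\lambda,k)\qquad\text{for }x=(n,x'),\ n\ge1 .$$

(iii) $u_h(k)$ is nonincreasing in each $|k_i|\le\pi$, and $\inf_ku_h(k)\ge-o(1)$ as $h\downarrow0$.

(iv) $\sup_hg_h(x)\to0$ as $|x|\to\infty$.

(v) For small $h$, $\ 1-u_h(se_1)\le Cs^2\ell(h)/h$.

*Proof.* (i) This is the infrared bound, by the argument of [FSS]. For a real edge function $\theta$, put $f_x=\sum_{e\ni x}\theta_e$ and
$$F(\theta)=E\Big[e^{i(\theta,\xi)}\prod_x\Big(h+\sum_{e\ni x}\xi_e\Big)\Big]=e^{-|\theta|^2/2}Z_{h+if}.$$
Cauchy–Schwarz across a cut gives $|F(\theta)|^2\le F(\theta')F(\theta'')$. Here $\theta',\theta''$ vanish on the cut and are the odd extensions of $\theta$ from the two halves. A maximizer of $|F|$ with the most zero entries must therefore be $\theta=0$. At second order this says $-\partial_f^2\log Z\le|\theta|^2$. Taking $\theta_{bw}=\psi_b-\psi_w$ for arbitrary $\psi$ gives (i).

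(ii) The left side equals $\langle0,x\rangle-m_0m_x$. By reflection positivity it is a bounded positive definite function of $(n-1,x')$ on the semigroup $\mathbb N_0\times\mathbb Z^{d-1}$, with involution $x'\mapsto-x'$. Such functions have the stated representation [BCR, Chapter 4].

(iii) In the same way, the transverse Fourier transform of $-q_xg_h(x)$ at each fixed momentum is a positive mixture of the sequences $\lambda^{|n|-1}$, for $n\ne0$. The sum
$$\sum_{n\ne0}\lambda^{|n|-1}e^{ins}=\frac{2(\cos s-\lambda)}{1-2\lambda\cos s+\lambda^2}$$
increases with $\cos s$. Multiplication by $-q_x$ shifts each momentum by $\pi$ and changes the sign, so $\hat g_h$ also increases with each $\cos k_i$. Its minimum is $\hat g_h(\pi,\dots,\pi)=-m'(h)$. Now use Lemma 3.

(iv) By (ii), $g_h(x)\le g_h(n'e_1)$ for every odd $n'\le n=|x|_\infty$. Average over $n'$, and use $g_h\ge0$ and (i). This gives
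$$g_h(x)\le C\int \frac{F_n(k_1)}{n\,\varepsilon(k)}\,dk,$$
where $F_n\le n$ is the Fejér kernel. The integral tends to $0$ by dominated convergence.

(v) Consider the charge $q_x1_{x\text{ unmatched}}=q_x(1-\sum_{e\ni x}1_{e\in M})$. The Fourier transform of its covariance is $hm(h)(1-u_h)$. At momentum $se_1$ the edges not parallel to $e_1$ cancel. Let $H(x)$ be the covariance of the indicators of the edges $\{0,e_1\}$ and $\{x,x+e_1\}$. Then
$$hm(h)\big(1-u_h(se_1)\big)=|1-e^{is}|^2\,\hat H(s+\pi,\pi,\dots,\pi).$$
The function $H$ is reflection positive in directions $2,\dots,d$. As in (iii), $\hat H$ increases with $\cos k_i$ for $i\ge2$. So the value of $\hat H$ above is at most its average over $k'=(k_2,\dots,k_d)$. By (6) and (i), that average is at most
$$\sum_n|H(ne_1)|\le C+C\sum_ng_h(ne_1)\le C+C\int\min(h^{-1},|k'|^{-2})\,dk'\le C\ell(h).\qquad∎$$

## 4. The flow equation

**Proposition 5.** As $h\downarrow0$, uniformly in $k$,
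$$h\,\partial_hu_h(k)=u_h(k)-u_h(k)^2+o(1).$$

*Proof.* Work on a torus with $L\ge L_0(h)$ large, with tilted activities
$$h_x(s)=h\,e^{sq_xA_x},\qquad |A_x|\le1,\quad -1\le s\le1 .$$
All estimates are uniform in $A$ and $s$. Put $\varphi(S)=\partial_s\log\langle S\rangle$. Identity (3) in $\mathbb T-S$ gives
$$|\varphi(S\cup x)-\varphi(S)|=|\partial_s\log m_x^S|\le1. \tag{13}$$
In particular $c\le m_x(s)\le C$ and $\langle S\rangle\le C^{|S|}$.

We will show that $m_bm_w$ is nearly independent of $s$ for most edges $bw$. Differentiating this twice gives the equation.

**Step 1: $g$ decays uniformly in tilted states.** Fix $x\ne y$. Sample independent matchings $M_1,M_2$ on $\mathbb T-x-y$ and $\mathbb T$ if $q_x\ne q_y$, and on $\mathbb T-x$ and $\mathbb T-y$ otherwise. Starting at $x$, reveal the partner of the current vertex alternately in $M_2$ and $M_1$. Stop at $y$ or at an unmatched vertex. A given path $\gamma:x\to y$ appears with probability $v_\gamma^2/\langle x,y\rangle$ or $v_\gamma^2/(m_xm_y)$, which is at least $cv_\gamma^2$.

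Let $Y_i$ be the $s$-derivative of the log-probability of what has been revealed about $M_i$. The processes $Y_1,Y_2$ are martingales that move on alternate steps.

Let $S_i$ consist of the vertices deleted or revealed as matched in $M_i$. Then $Y_i$ is $\varphi(S_i)$ minus its initial value, up to a bounded final term if an unmatched vertex is found. Since $|S_1\triangle S_2|\le2$ at all times, (13) gives $|Y_1-Y_2|\le C$.

Now $Y_2$ is a martingale transform of $Y_2-Y_1$ with multipliers in $\{0,1\}$. Burkholder's inequality [Bu] bounds such a transform in $L^p$, $p\ge2$, with constant $p-1$. Hence $\|Y_2\|_p\le Cp$, and
$$\sum_{\gamma:x\to y}v_\gamma^2|\varphi(\gamma)|^p\le(Cp)^p .$$
By (1) and Hölder's inequality, $|\partial_sg|\le Cp\,g^{1-1/p}$. Choosing $p=\log(1/g)$ gives $|\partial_s\log\log(1/g)|\le C$ whenever $g\le e^{-2}$.

So the uniform decay in Lemma 4(iv) persists for all $|s|\le1$. Since $\sum_yg(x,y)\le C/h$ by (3), it follows that
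$$\max_x\sum_yg(x,y)^2=o(1/h). \tag{14}$$

**Step 2: local statistics are insensitive to the tilt.** For a finite set $D$ of disjoint edges, write $P_s(D)=P_s(D\subset M)$. We claim that
$$\sum_x|\partial_sP_s(D+x)|=o(N). \tag{15}$$

Let $\rho=\sum_{x\text{ unmatched}}q_xA_x$, so that $\partial_s$ acts as covariance with $\rho$. Let $M_1,M_2$ be independent samples, and let $\Omega$ be their union as a multiset. Put $X=\rho(M_1)-\rho(M_2)$.

Given $\Omega$, each path component is shared between $M_1$ and $M_2$ in one of two equally likely ways, independently. Thus $X=\sum\pm\delta_\gamma$ with independent signs and $|\delta_\gamma|\le2$. Let $V=E[X^2\mid\Omega]=\sum\delta_\gamma^2$. Since $E[X^4\mid\Omega]=3V^2-2\sum\delta_\gamma^4$, the fourth cumulant of $X$ is
$$2\,\partial_s^4\log Z=3\operatorname{Var}V-2E\sum\delta_\gamma^4 .$$
The left side is $O(hN)$, by (7) and Cauchy's estimates. The expected number of paths is also $O(hN)$. Hence
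$$\operatorname{Var}V\le ChN. \tag{16}$$

We prove (15) by induction on $|D|$, starting from $D=\emptyset$. For an edge $e$ disjoint from $D$, let
$$\zeta=1_{D\subset M}\big(P_s(D)1_{e\in M}-P_s(D\cup e)\big).$$
Define $\zeta_x$ likewise from the translates $D+x$ and $e+x$. Each $\zeta_x$ has mean zero.

The variable $Q=\sum_x\zeta_x(M_1)\zeta_x(M_2)$ depends only on $\Omega$. Expanding $X^2$ therefore gives
$$2\sum_x\operatorname{Cov}(\zeta_x,\rho)^2=-E[QX^2]=-\operatorname{Cov}(Q,V).$$
By (6) and (14), $\operatorname{Var}Q=\sum_{x,y}\operatorname{Cov}(\zeta_x,\zeta_y)^2=o(N/h)$. With (16), we obtain $\sum_x\operatorname{Cov}(\zeta_x,\rho)^2=o(N)$.

Finally, $\operatorname{Cov}(\zeta,\rho)=P_s(D)\,\partial_sP_s(D\cup e)-P_s(D\cup e)\,\partial_sP_s(D)$. Also $|\partial_sP_s(D\cup e)|\le C_DP_s(D)$ by (13). So
$$|\partial_sP_s(D\cup e)|^2\le C_D\big(|\operatorname{Cov}(\zeta,\rho)|+|\partial_sP_s(D)|\big).$$
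Summing over translates completes the induction.

**Step 3: dimer probabilities determine $\langle b,w\rangle$.** Consider a pointwise limit, as $h\to0$, of translates of tilted states. Assume that every edge has probability $1/2d$ in the limit. Fix any black site $b$ and white site $w$, and let $P^{bw}$ be the limiting law of the matching of $\mathbb Z^d-b-w$. We show that $P^{bw}$-almost surely a finite augmenting path joins $b$ to $w$.

No other vertex is unmatched, since $h\to0$. Orient edges from black to white, and let $f_e=\frac1{2d}-1_{e\in M}$. This flow has divergence $\delta_b-\delta_w$.

An edge $xy$ has probability $m_xm_y+g(x,y)$. So two applications of (5), together with Step 1, give $E^{bw}f_e\to0$ as $e\to\infty$. By (5) and (6), distant edges decorrelate under $P^{bw}$. Hence, almost surely along some sequence $K\to\infty$, the flow viewed on $K^{-1}\mathbb Z^d$ converges weakly to $0$, separately in each of the $2d$ edge directions.

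Fix such a matching, and suppose it has no augmenting path. Let $W$ consist of the black vertices reachable from $b$ by alternating paths, together with all their neighbours. Then $w\notin W$. Every edge of $\partial W$ is unmatched and has its white end in $W$, so it carries flow $1/2d$ into $W$.

Let $W'$ be $W$ or $W^c$, and let $\psi\ge0$ have finite support. Summing $\psi\operatorname{div}f$ over $W'$ gives
$$\frac1{2d}\sum_{e\in\partial W}\psi(e\cap W')\le\Big|\sum_{e=(x,y)\subset W'}f_e\,(\psi(x)-\psi(y))\Big|. \tag{17}$$
We dropped the term $\psi(b)$ or $\psi(w)$, which has the same sign as the left side.

Take $\psi=1_{[-K,K]^d}$ and $V_K=|W'\cap[-K,K]^d|$. The isoperimetric inequality and (17) give $V_K^{1-1/d}\le C(V_{K+1}-V_K)$. So $V_K\ge cK^d$ for large $K$, for both choices of $W'$.

Inequality (17) also shows that $\partial W$ has $O(K^{d-1})$ edges in this box. By compactness of sets of bounded perimeter, $W/K$ converges in $L^1_{\rm loc}$ along a subsequence to a set $W_\infty$. Both $W_\infty$ and its complement have positive measure in $(-1,1)^d$.

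Now take $\psi$ to be a smooth cutoff at scale $K$. The indicator of $W/K$ converges strongly and $f$ converges weakly to $0$. So the right side of (17) is $o(K^{d-1})$. Thus $W_\infty$ has zero perimeter in $(-1,1)^d$, a contradiction.

The existence of an augmenting path in a given box is a finite union of events $\{D\subset M\}$. Every nonempty intersection of these events has the same form, with $D$ containing the matched edges of an augmenting path. Flipping that path gives a matching $D'$ covering $V(D)\cup\{b,w\}$, and
$$\langle b,w\rangle\,P^{bw}(D)=P(D').$$
Apply inclusion–exclusion and let the box grow. This expresses $\langle b,w\rangle$ by a universal formula in the dimer probabilities.

**Step 4: rigidity.** We claim that
$$\sum_{\text{edges }bw}|m_b(s)m_w(s)-m^2|=o(N). \tag{18}$$
Suppose not. By (15) and a diagonal argument, we can translate and pass to a limit with two properties. The tilted and untilted limits have the same dimer probabilities, and $m_bm_w\ne m^2$ for some edge $bw$ in the tilted limit.

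By Step 3, the two limits agree on every black–white pair. By Step 1, $m_{b'}m_{w'}\to m^2$ in the tilted limit whenever $|b'-w'|\to\infty$. Send $b'$ and $w'$ to infinity, far from each other, in the identity
$$m_bm_w=\frac{(m_bm_{w'})(m_{b'}m_w)}{m_{b'}m_{w'}} .$$
This gives $m_bm_w=m^2$, a contradiction.

**Step 5: differentiation.** By (7), $N^{-1}\sum_{bw}m_b(s)m_w(s)$ is analytic and bounded in a fixed disc around $0$. By (18) and Vitali's theorem, its second derivative at $0$ is $o(1)$.

Take $A_x=\cos(k\cdot x)$ for a torus momentum $k$, so that $\|A\|_2^2\ge N/2$. At $s=0$, in terms of the torus quantities,
$$\partial_sm_x=-q_xm(h)u_h(k)A_x,\qquad \sum_x\partial_s^2m_x=\big(hm'(h)-h^2\partial_h\hat g_h(k)\big)\|A\|_2^2 .$$
Therefore
$$\partial_s^2\sum_{bw}m_bm_w=2d\,m(h)\|A\|_2^2\Big[hm'(h)-h^2\partial_h\hat g_h-m(h)\,u_h^2\Big(1-\frac{\varepsilon(k)}{2d}\Big)\Big].$$
Let $L\to\infty$. We have $hm'(h)=o(1)$, and $u_h^2\varepsilon=o(1)$ by Lemma 4(i) and (iii). So $h^2\partial_h\hat g_h/m(h)=-u_h^2+o(1)$. Differentiating $u_h=h\hat g_h/m(h)$ gives the proposition. ∎

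## 5. Debye–Hückel screening

Proposition 5 and Gronwall's inequality have the following consequence. If $h\to0$ and $u_h(k)\to1/(1+\Gamma)$, where $k$ may vary and $\Gamma\in[0,\infty]$, then
$$u_{\tau h}(k)\to\frac{\tau}{\tau+\Gamma}\qquad\text{for each }\tau>0. \tag{19}$$

From now on $r$ is a large power of $2$. Fix a small $h_1$, and define $h(r)\in(0,h_1)$ and $\kappa(r)$ by
$$u_{h(r)}(e_1/r)=\tfrac12,\qquad \kappa(r)=r^2h(r).$$
A solution exists because $u_{h_1}(e_1/r)\to1$ as $r\to\infty$, while $u_h(e_1/r)\to0$ as $h\to0$. It is unique because $\partial_hu_h>0$ at the level $\frac12$. Lemma 4(i) and (v) give
$$c\le\kappa(r)\le C\ \ (d\ge4),\qquad c\le\kappa(r)\le C\log r\ \ (d=3). \tag{20}$$

Moreover, as $r\to\infty$ and $t\to0$ in any manner,
$$u_t(e_1/r)=\frac t{t+h(r)}+o(1). \tag{21}$$
When $\log(t/h(r))$ is bounded, this is Gronwall's inequality again. Outside that range, use $-o(1)\le u_t\le1$ and the fact that, for small $t$, each level in $(0,1)$ is crossed only upward as $t$ increases.

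**Lemma 6.** For each fixed power of two $M$, $\ \kappa(Mr)\ge(1-o(1))\kappa(r)$. There is a density-one set $J$ along which $\kappa(2^{j+i})/\kappa(2^j)\to1$ for every $i\in\mathbb Z$.

*Proof.* For a real characteristic function $u$, the function $\sqrt{1-u}$ is subadditive. Hence $1-u_t(e_1/r)\le M^2(1-u_t(e_1/Mr))$.

Suppose $h(Mr)/h(r)\to\beta<\infty$ along a subsequence. Taking $t=\tau h(r)$ in (21) gives $1/(1+\tau)\le M^2\beta/(\beta+\tau)$. Letting $\tau\to\infty$ gives $M^2\beta\ge1$, which is the first claim.

So the increments of $\log\kappa(2^j)$ are at least $-o(1)$. By (20), the sum of the first $n$ increments is $o(n)$. Their absolute values therefore tend to $0$ in Cesàro mean, and a diagonal argument gives $J$. ∎

**Proposition 7.** Along $r=2^j$ with $j\in J$, for all $\tau>0$ and $k\in\mathbb R^d$,
$$u_{\tau h(r)}(k/r)\to\frac\tau{\tau+|k|^2}.$$

*Proof.* By (21) and Lemma 6, this holds for $k=2^ie_1$, $i\in\mathbb Z$. With Lemma 4(iii) and cubic symmetry, it follows that the underlying probability measures are tight.

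Take a subsequential limit at $\tau=1$. It is nonnegative, so we can write it as $1/(1+\Gamma(k))$. By (19), $\tau/(\tau+\Gamma)$ is a characteristic function for every $\tau$. Thus $\tau\Gamma/(\tau+\Gamma)$ is conditionally negative definite and has a subadditive square root.

Let $\tau\to\infty$. Since $\Gamma$ is finite near $0$, subadditivity makes it finite everywhere. It is then continuous and conditionally negative definite. The Lévy–Khintchine formula and cubic symmetry give
$$\Gamma(k)=a|k|^2+\int(1-\cos k\cdot y)\,\Pi(dy).$$
For $k=2^ie_1$,
$$0=4\Gamma(k)-\Gamma(2k)=2\int(1-\cos2^iy_1)^2\,\Pi(dy).$$
This holds for all $i\in\mathbb Z$, so $\Pi$ is supported on $\{y_1=0\}$. By symmetry $\Pi=0$. Finally, $\Gamma(e_1)=1$ gives $a=1$. ∎

## 6. Passing to zero activity

Fix a close-packed state and put
$$\chi(r)=\sum_{|x|_\infty\le r}g_0(x),\qquad g_0(\psi,\psi)=\sum_{x,y}\psi_x\psi_y\,g_0(x-y).$$
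Let $B$ be a cube of side $r$ and let $\psi:B\to[-1,1]$. Let $\psi^+$ and $\psi^-$ be the $2r$-periodic extensions of $\psi$ by even and odd reflection. Using normalized Fourier coefficients, set
$$\mathcal Q_t(\psi^\pm)=\sum_k|\widehat{\psi^\pm}(k)|^2\,\hat g_t(k).$$

**Proposition 8 (Dirichlet–Neumann bracketing).** For $0<t\le c/\chi(r)$,
$$\mathcal Q_t(\psi^-)-\mathcal E\ \le\ \frac{g_0(\psi,\psi)}{|B|}\ \le\ \mathcal Q_t(\psi^+)+\mathcal E,\qquad \mathcal E=Ct\chi(r)^2+\frac{\delta(t)}t .$$
Here $\delta(t)\to0$ as $t\to0$, independently of $r$ and $\psi$.

*Proof.* Work on the torus with a background activity $h$. At the end we let $L\to\infty$, and then $h\to0$ along the sequence defining the state.

First switch on the activities $h+t'1_B$ for $0\le t'\le t$. Initially $\Lambda\le\chi(r)+o(1)$. As long as $m/2\le m_x\le2$ on $B$, Lemma 2 gives
$$|d\Lambda/dt'|\le C\Lambda^2\quad\text{a.e.},\qquad |dm_x/dt'|\le\Lambda .$$
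If $c$ is small, these bounds on $m_x$ therefore persist up to time $t$, and $\Lambda\le2\chi(r)$ throughout. Let $g_{t,B}$ be the final two-point function. Another application of Lemma 2 gives
$$|g_{t,B}(\psi,\psi)-g_h(\psi,\psi)|\le Ct\chi(r)^2|B|. \tag{22}$$

For complex $|s|<1$, define
$$\Phi(s)=\log\frac{Z_{h+t(1+sq\psi)1_B}}{Z_h},\qquad \Phi^\pm(s)=\frac{|B|}N\log\frac{Z_{h+t+tsq\psi^\pm}}{Z_h}.$$
Each reflection reverses $q$ and conjugates $s$. So (11) gives
$$\Phi(s)\le\Phi^-(s)\quad(s\text{ real}),\qquad \operatorname{Re}\Phi(s)\le\operatorname{Re}\Phi^+(s)\quad(s\text{ imaginary}).$$

By (12), these inequalities are nearly equalities at $s=0$. Indeed, in the limit,
$$0\le\Phi^\pm(0)-\Phi(0)\le|B|\Big(\int_0^tm(h')\,dh'-\log(1+tm)\Big)=:\eta(t)\,t|B|,$$
and $\eta(t)\to0$ by Lemma 3.

By (7) and Cauchy's estimates, the fourth derivatives of $\Phi$ and $\Phi^\pm$ are $O(t|B|)$ for $|s|\le\frac14$. Also
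$$\Phi''(0)=-t^2g_{t,B}(\psi,\psi),\qquad (\Phi^\pm)''(0)\to-t^2|B|\,\mathcal Q_t(\psi^\pm).$$
Average each inequality over $\pm s$ and expand to second order. This places $g_{t,B}(\psi,\psi)/|B|$ between $\mathcal Q_t(\psi^-)$ and $\mathcal Q_t(\psi^+)$, up to an error
$$\frac Ct\big(\eta(t)|s|^{-2}+|s|^2\big).$$
Let $|s|$ tend to $0$ slowly with $t$, and use (22). ∎

**Proposition 9.** For all large dyadic $r$, $\ c\le h(r)\chi(r)\le C$.

*Proof.* *Upper bound.* Let $\psi$ have mean zero, and take $t=\tau/(\chi(r)+1/h(r))$. Every nonzero momentum of $\psi^+$ has a coordinate of size at least $\pi/r$. At such momenta, Lemma 4(iii) and (21) give $\hat g_t\le1/h(r)+o(1)/t$. Given $\epsilon>0$, choose $\tau$ small. For large $r$, Proposition 8 then gives
$$g_0(\psi,\psi)\le\frac{\|\psi\|_2^2}{h(r)}+\epsilon|B|\Big(\chi(r)+\frac1{h(r)}\Big).$$

Take $\psi=1_{B'}-M^{-d}1_B$, where $M$ is a power of two and $B'\subset B$ is a cube of side $r/M$. Since $g_0\ge0$,
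$$g_0(\psi,\psi)\ge|B'|\big(2^{-d}\chi(r/2M)-2M^{-d}\chi(r)\big).$$
With $\epsilon=M^{-2d}$, we get $\chi(r/2M)\le C/h(r)+CM^{-d}\chi(r)$.

Lemma 6 gives $h(r/2M)\le5M^2h(r)$ for large $r$. So $y(r)=h(r)\chi(r)$ satisfies
$$y(r/2M)\le CM^2+CM^{2-d}y(r),$$
with $C$ independent of $M$. Since $d\ge3$, we can fix $M$ with $CM^{2-d}\le\frac12$.

Lemma 4(i), applied to the indicator of a cube, gives $\chi(r)\le Cr^2$. With (20), this gives $y(r)\le C\log r$. Iterating the inequality toward larger scales now shows that $y$ is bounded.

*Lower bound.* On $B=\{0,\dots,r-1\}^d$ take $\psi=\prod_i\sin(\pi(x_i+\frac12)/r)$. Then $\mathcal Q_t(\psi^-)=2^{-d}\hat g_t(k_*)$, where $k_*=(\pi/r,\dots,\pi/r)$.

Monotonicity and subadditivity give $1-u_t(k_*)\le(4d)^2(1-u_t(e_1/r))$. By (21), this is at most $\frac12$ when $t$ is a suitable fixed multiple of $h(r)$. Then (19) gives $u_{\tau h(r)}(k_*)\ge c\tau-o(1)$ for each fixed $\tau\le1$.

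Apply Proposition 8 with $t=\tau h(r)$, which the upper bound permits for small $\tau$. Since $g_0(\psi,\psi)\le|B|\chi(r)$, we obtain $h(r)\chi(r)\ge c-C\tau-o(1)$. Take $\tau$ small. ∎

## 7. Proof of the theorem

Let $\mathcal G(y)=c_d|y|^{2-d}$ be the solution of $-\Delta\mathcal G=\delta_0$. For large $j$, set
$$k_j=\frac{c_d}{m\,\kappa(2^j)} .$$
The stated properties of $k_j$ follow from (20) and Lemma 6. Since $U=g_0/m^2$, part (a) follows from (1) and Proposition 9. For part (b), let $r=2^j\to\infty$ with $j\in J$.

### 7.1 Weak convergence

For $a\in\{0,1\}^d$, define
$$\mu_r^a=\frac{h(r)}m\sum_x(-1)^{a\cdot x}g_0(x)\,\delta_{x/r}.$$
We show that $\mu_r^0\to\mathcal G(y)\,dy$ and $\mu_r^a\to0$ for $a\ne0$, vaguely. By Proposition 9 and Lemma 6, subsequential limits $\mu^a$ exist and satisfy $|\mu^a|([-K,K]^d)\le CK^2$ for $K\ge1$.

Let $\zeta\in C_c^\infty(\mathbb R^d)$ and $\psi(x)=(\Delta\zeta)(x/r)$. Choose a dyadic $K$ so that a cube of side $K$ contains the support of $\zeta$ in its interior. Apply Proposition 8 on the corresponding cube of side $Kr$, with $t=\tau h(r)$ and $\tau$ small. Then $h(r)\mathcal E\le C_K\tau+o(1)$.

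The Fourier coefficients decay rapidly and $|u_t|\le1$. So Proposition 7 gives
$$\frac{h(r)}m\mathcal Q_t(\psi^\pm)\to\sum_{k\in(\pi/K)\mathbb Z^d}\frac{|k|^4\,|\widehat{\zeta^\pm}(k)|^2}{\tau+|k|^2}.$$
As $\tau\to0$, both sums tend to $K^{-d}\int|\nabla\zeta|^2$. Writing $\tilde\zeta(y)=\zeta(-y)$, we conclude that
$$\langle\mu^0,\Delta\zeta*\Delta\tilde\zeta\rangle=\int|\nabla\zeta|^2 .$$

The function $\mathcal G$ satisfies the same identity. Both $\mu^0$ and $\mathcal G$ are even, so polarization gives $\Delta^2(\mu^0-\mathcal G)=0$. A tempered biharmonic distribution is a polynomial. This one has mass $O(K^2)$ on $[-K,K]^d$, so it vanishes because $d\ge3$.

For $a\ne0$, use $\psi(x)=(-1)^{a\cdot x}\zeta(x/r)$. The Fourier mass of $\psi^\pm$ concentrates near $\pi a$, where $u_t\to0$ by Lemma 4(i) and (iii). The same argument gives $\langle\mu^a,\zeta*\tilde\zeta\rangle=0$ for all $\zeta$. Hence $\mu^a=0$.

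### 7.2 Pointwise convergence

Let $x^*/r\to p$, where every $p_i\ne0$. By symmetry we may assume all $p_i>4\delta$, for some $0<\delta<1$. Choose a smooth, even, positive definite function $\beta$, supported in $(-\delta,\delta)$, with $\beta(0)=1$. Put
$$F_r(\xi)=\sum_xg_0(x)\,e^{i\xi\cdot(x-x^*)}\prod_i\beta\Big(\frac{x_i-x_i^*}r\Big).$$
We claim that for each coordinate $i$ and each $n_0$,
$$|F_r(\xi)|\le C\chi(r)\,\big(1+r\operatorname{dist}(\xi_i,\pi\mathbb Z)\big)^{-n_0}. \tag{23}$$

Take $i=1$ and insert Lemma 4(ii). The factor $q_x$ only shifts $\xi$ by $(\pi,\dots,\pi)$, and we absorb this shift. For fixed $(\lambda,k)$, the sum factors into a transverse part and a longitudinal part.

The transverse part has modulus $b(k+\xi')$, where
$$b(k)=\sum_{x'}e^{ik\cdot x'}\prod_{i\ge2}\beta(x_i/r)\ \ge0 .$$

In the longitudinal part only terms with $n-1\ge2\delta r$ contribute. The $l$-th differences of $\beta((n-x_1^*)/r)|\lambda|^{n-1}$ are therefore $O(r^{-l}|\lambda|^{\delta r})$. Summation by parts bounds this factor by
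$$Cr|\lambda|^{\delta r}\big(1+r\operatorname{dist}(\xi_1,\pi\mathbb Z)\big)^{-n_0}.$$

Now $r|\lambda|^{\delta r}\le C\sum_{n\le\delta r,\ n\text{ odd}}\lambda^{n-1}$. Using Lemma 4(ii) in reverse,
$$\sum_{n\le\delta r,\ n\text{ odd}}\int\lambda^{n-1}b(k+\xi')\,d\nu\le\chi(r).$$
This proves (23).

By Fourier inversion, $g_0(x^*)=(2\pi)^{-d}\int F_r(\xi)\,d\xi$. Split the integral into cubes centred at the points $\pi a$, and rescale each cube by $r$. By §7.1, $h(r)F_r(\pi a+\xi/r)/m$ converges pointwise. The limit is $0$ for $a\ne0$. For $a=0$ it is the Fourier transform of $y\mapsto\mathcal G(p+y)\prod_i\beta(y_i)$. Proposition 9 and (23) with $n_0=d+1$ justify dominated convergence. Therefore
$$\frac{r^dh(r)}m\,g_0(x^*)\to\mathcal G(p),\qquad\text{that is,}\qquad \frac{g_0(x^*)}{m^2}=\frac{k_j\,(1+o(1))}{|x^*|^{d-2}}. \tag{24}$$

### 7.3 Superposition

Let $\epsilon=\max_{a\ne b}g_0(x_a-x_b)$. By Lemma 4(iv), $\epsilon\to0$ as the sites separate. Delete $x_1,\dots,x_n$ one at a time and apply (5), which passes to the limit state.

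Each deletion changes the values of $g$ between distinct remaining sites by $O(\epsilon^{3/2})$. Deleting $x_a$ multiplies $m_{x_b}$ by
$$1-q_{x_a}q_{x_b}\,g_0(x_a-x_b)/m^2+O(\epsilon^{3/2}).$$
Since $\langle x_1,\dots,x_n\rangle=\prod_bm_{x_b}^{x_1,\dots,x_{b-1}}$, we obtain
$$\omega(x_1,\dots,x_n)=1-\sum_{a<b}q_{x_a}q_{x_b}\frac{g_0(x_a-x_b)}{m^2}+O(\epsilon^{3/2}).$$
Inserting (24) proves part (b). ∎
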